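\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{cons}[theorem]{Construction}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\cL{\mathcal L}
\def\cS{\mathcal S}
\def\PG{{\rm PG}}
\def\GF{{\rm GF}}
\def\Tr{{\rm Tr}}

\begin{document}

\baselineskip=16pt

\title{Embedding partial linear spaces in finite projective planes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\renewcommand{\thefootnote}{}\footnotetext{\emph{Mathematics Subject Classification (2020):} Primary 51E15; Secondary 51A45, 51E23, 12K10}}

\begin{abstract}
We prove that every finite partial linear space can be embedded in a finite projective plane, which answers a question of Erd\H{o}s and Welsh. The plane is explicit and is a symplectic semifield plane of even order. We also deduce that any finitely many finite projective planes are subplanes of a single finite plane, and that every set of mutually orthogonal Latin squares embeds in a complete set.
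\end{abstract}

\section{Introduction}

Let $\cL$ be a {\em partial linear space}, i.e., a set of points together with a family of subsets, called lines, such that every line has at least two points and two distinct points lie on at most one line. A {\em flag} of $\cL$ is an incident point--line pair. An {\em embedding} of $\cL$ in a projective or affine plane $\Pi$ sends the points and the lines of $\cL$ injectively to points and lines of $\Pi$, preserving both incidence and non--incidence.

By the free completion of M.~Hall \cite{Hall}, every partial linear space embeds in a projective plane, but this plane is in general infinite even when $\cL$ is finite. In the 1970s Erd\H{o}s \cite{E} and Welsh \cite{W} asked whether every finite partial linear space embeds in a {\em finite} projective plane. In the language of matroids, the question is whether every finite simple matroid of rank three is a restriction of a finite projective plane. It also arises in model theory \cite{CK}.

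As for positive results, finite partial Steiner systems embed in finite Steiner systems \cite{G}, and there are embedding theorems for linear spaces whose parameters are close to those of a plane \cite{M}. The closest general result known to us is due to Moorhouse and Williford \cite{MW}, who embedded every finite partial linear space in a finite translation {\em net}. Such a net comes from a partial spread, whereas a plane requires a spread.

This paper answers the question in the affirmative. We prove that if $\cL$ has $v$ points, $b \ge 1$ lines and $f$ flags, then $\cL$ embeds in a semifield plane of order
$$
q^{\,3^{f-b-1} m},
$$
for every even prime power $q$ and every odd integer $m > 8v^2$ (Theorem \ref{main}).

The plan of the proof has an analogue in subspace codes. Cossidente, Marino and Pavese \cite[Theorem 3.13]{CMP} refined the linkage construction of \cite{GT} as follows; see also \cite{K}. A subspace $\gamma$ is fixed, a code is placed in the quotient by $\gamma$, and the final codewords are chosen in the preimages of its members. Over a partial spread contained in that code, a wider range of choices can be made, one preimage at a time, without conflict. Our proof has two similar layers, although no theorem of \cite{CMP} is needed. A given partial spread is first realized in a quotient, and then each of its members is lifted independently of the others. The tool which keeps all these lifts inside a complete spread is the family of semifields of Kantor and Williams \cite{KW}. The new observation is that their parameters can be used for interpolation, each field in a chain of subfields taking care of one vector.

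Section \ref{s1} recalls these semifields. In Section \ref{s2} we show that a large class of partial spreads is induced by semifield spreads, and we derive the embedding theorem. Section \ref{s3} gives some consequences and a lower bound on the order of the semifield plane.

All dimensions are vector space dimensions. Vectors are written as columns, and two subspaces are called disjoint if they meet in the zero vector.

\section{Preliminaries}\label{s1}

Let $V$ be a vector space of dimension $2k$ over $\GF(q)$. A {\em spread} of $V$ is a set of $q^k+1$ pairwise disjoint $k$--subspaces. The vectors of $V$ and the cosets of the members of a spread are the points and the lines of an affine plane of order $q^k$. Adding the line at infinity gives a projective plane of the same order. A spread is {\em symplectic} if its members are totally isotropic for a non--degenerate alternating form.

A finite {\em presemifield} is a finite abelian group $F$ with a biadditive product $*$ without zero divisors. If $F$ is a vector space over $\GF(q)$ and the maps $x \mapsto x*y$ are linear, then $\{0\} \times F$ and the subspaces
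$$
S_y = \{(x, x*y) \;\; | \;\; x \in F\}, \quad y \in F,
$$
form a spread of $F \times F$. It is called a {\em semifield spread} and its plane a {\em semifield plane}. For these facts we refer to \cite{D}.

Let $q$ be even and let $F = F_0 \supset F_1 \supset \dots \supset F_n = \GF(q)$ be a chain of finite fields with $[F:F_n]$ odd. Denote by $\Tr_i$ the trace from $F$ to $F_i$, so that $\Tr_0$ is the identity. For $\zeta = (\zeta_1, \dots, \zeta_n) \in F^n$ put
\begin{equation}\label{kw}
x * y = x y^2 + \sum_{i=1}^n \Big( \Tr_i(\zeta_i x)\, y + \zeta_i \, \Tr_i(xy) \Big).
\end{equation}
The next result is due to Kantor and Williams. We include a proof, since it is essential here that $\zeta$ is arbitrary.

\begin{lemma}[\cite{KW}]\label{semifield}
For every $\zeta \in F^n$, the product \eqref{kw} defines a presemifield. The associated spread $\cS_\zeta$ of the $\GF(q)$--space $F \times F$ is symplectic.
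\end{lemma}
\begin{proof}
The product is additive in $y$ and $\GF(q)$--linear in $x$. Suppose that $x*y = 0$ and put $w = xy$, $c_i = \zeta_i x$. Multiplication by $x$ gives
\begin{equation}\label{zero}
w^2 + \sum_{i=1}^n \Big( \Tr_i(c_i)\, w + c_i \, \Tr_i(w) \Big) = 0 .
\end{equation}
We prove that $\Tr_j(w) = 0$ for $j = n, n-1, \dots, 0$. Assume that $\Tr_i(w) = 0$ for all $i > j$ and apply $\Tr_j$ to \eqref{zero}. If $i \le j$, the $i$--th summand is sent by $\Tr_i$ to $2\,\Tr_i(c_i)\Tr_i(w) = 0$, and so it is sent to zero by $\Tr_j$ as well. If $i > j$, it is sent to $\Tr_i(c_i) \Tr_j(w)$. Hence
$$
\Tr_j(w) \Big( \Tr_j(w) + \sum_{i > j} \Tr_i(c_i) \Big) = 0 .
$$
For $j = n$ this says that $\Tr_n(w) = 0$. For $j < n$ it shows that $\Tr_j(w) \in F_{j+1}$. Since $[F_j : F_{j+1}]$ is odd, the trace from $F_j$ to $F_{j+1}$ fixes $F_{j+1}$ pointwise, and thus $\Tr_j(w) = \Tr_{j+1}(w) = 0$. The case $j = 0$ gives $xy = 0$, so there are no zero divisors.

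Finally,
$$
\Tr_n\big(x'(x*y)\big) = \Tr_n(xx'y^2) + \sum_{i=1}^n \Tr_{F_i/F_n} \Big( \Tr_i(\zeta_i x) \Tr_i(x'y) + \Tr_i(\zeta_i x') \Tr_i(xy) \Big)
$$
is symmetric in $x$ and $x'$. Therefore the members of $\cS_\zeta$ are totally isotropic for the form $((x,z),(x',z')) \mapsto \Tr_n(xz' + x'z)$.
\end{proof}

Let $A_1, \dots, A_b$ be non--zero subspaces of $U = \GF(q)^d$. We call them {\em quadratically independent} if, whenever a quadratic form is given on each $A_h$, there is a quadratic form on $U$ inducing all of them. Geometrically, their images under the quadratic Veronese map span independent subspaces. Quadratically independent subspaces are pairwise disjoint, because two different values could be prescribed at a common non--zero vector. Hence they form a {\em partial spread}, where we allow the members to have different dimensions.

\section{On partial spreads induced by a semifield spread}\label{s2}

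In this section we show that quadratically independent subspaces of $U$ are cut out, on a copy of $U$, by members of a suitable spread $\cS_\zeta$. We then apply this to the subspaces defined by the lines of a partial linear space.

\subsection{The geometric setting}

{\bf Throughout this section $q$ is even.} Fix integers $d \ge 2$, $n \ge 1$ and an odd integer $m > 8d^2$. Put
$$
F_i = \GF\big(q^{3^{n-i}}\big), \;\; 1 \le i \le n, \qquad K = F_1, \qquad F = F_0 = \GF\big(q^{3^{n-1}m}\big).
$$

\begin{lemma}\label{triangular}
There are non--zero elements $t_1, \dots, t_n \in K$ such that, for $1 \le i, j \le n$,
$$
\Tr_{K/F_i}(t_j) = \begin{cases} t_j & \mbox{if } i \le j, \\ 0 & \mbox{if } i > j. \end{cases}
$$
\end{lemma}
\begin{proof}
Let $t_n = 1$ and, for $j < n$, let $t_j$ be a non--zero element of $F_j$ whose trace to $F_{j+1}$ is zero. If $i \le j$, then $t_j \in F_i$ and $[K:F_i]$ is odd, so the trace equals $t_j$. If $i > j$, the trace from $K$ to $F_i$ can be computed by passing through $F_j$ and $F_{j+1}$, and it is zero.
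\end{proof}

\begin{lemma}\label{sidon}
There are $\xi_1, \dots, \xi_d \in F$ such that the products $\xi_i \xi_j$, $1 \le i \le j \le d$, are linearly independent over $K$.
\end{lemma}
\begin{proof}
We use the Sidon set of Erd\H{o}s and Tur\'an \cite{ET}. Let $p$ be a prime with $d < p \le 2d$, let $r_i$ be the least non--negative residue of $i^2$ modulo $p$ and put $s_i = 2p(i-1) + r_i$. Dividing $s_i + s_j$ by $2p$ we recover $i+j$ and $r_i + r_j$. As $p$ is odd, these determine $ij$ modulo $p$ and hence $\{i, j\}$. Thus the sums $s_i + s_j$, $i \le j$, are distinct, and they are smaller than $4pd \le 8d^2 < m$. It is enough to take $\xi_i = \theta^{s_i}$, where $F = K(\theta)$.
\end{proof}

In particular $\xi_1, \dots, \xi_d$ are linearly independent over $K$. Consider the $K$--linear maps
$$
\varphi : K^d \longrightarrow F, \;\; \varphi(a) = \sum_{i=1}^d a_i \xi_i, \qquad \pi : F \longrightarrow K^d, \;\; \pi(z) = \big(\Tr_1(\xi_i z)\big)_{1 \le i \le d}.
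$$
The map $\varphi$ is injective and, the trace form being non--degenerate, $\pi$ is surjective. Let $W$ be the kernel of $\pi$. For $y \in F$, let $G(y)$ be the symmetric $d \times d$ matrix over $K$ with entries $\Tr_1(\xi_i \xi_j y^2)$.

\begin{lemma}\label{sym}
Let $a \in K^d$ and $y \in F$.
\begin{itemize}
\item[1)] Every symmetric $d \times d$ matrix over $K$ lies in the image of $G$.
\item[2)] $\pi(\varphi(a) y^2) = G(y) a$ and $\big(\Tr_1(\varphi(a) y)\big)^2 = a^T G(y) a$.
\item[3)] If $\zeta \in W^n$, then
\begin{equation}\label{short}
\varphi(a) * y = \varphi(a) y^2 + \sum_{i=1}^n \zeta_i \, \Tr_i(\varphi(a) y)
\end{equation}
and $\pi(\varphi(a) * y) = G(y) a$.
\end{itemize}
\end{lemma}
\begin{proof}
{\em 1)} By Lemma \ref{sidon}, the $K$--linear functionals $w \mapsto \Tr_1(\xi_i \xi_j w)$, $i \le j$, are independent. Hence their values can be prescribed arbitrarily. Moreover every $w \in F$ is a square.

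{\em 2)} The first equality follows from the $K$--linearity of $\Tr_1$. Both sides of the second are equal to $\Tr_1(\varphi(a)^2 y^2)$.

{\em 3)} Since $\zeta_i \in W$, we have $\Tr_1(\zeta_i \varphi(a)) = 0$ and hence $\Tr_i(\zeta_i \varphi(a)) = 0$. This gives \eqref{short}. The sum in \eqref{short} lies in $W$, because $W$ is a $K$--subspace and $F_i \subseteq K$. The last assertion now follows from {\em 2)}.
\end{proof}

Lemma \ref{sym} provides the two layers described in the Introduction. Let $\Gamma = \varphi(K^d) \times F$ and $\gamma = \{0\} \times W$, and identify $\Gamma/\gamma$ with $K^d \times K^d$ by means of $(\varphi(a), z) \mapsto (a, \pi(z))$. For every $\zeta \in W^n$, the subspace $S_y \cap \Gamma$ projects onto
$$
\alpha_y = \{(a, G(y)a) \;\; | \;\; a \in K^d\}.
$$
Thus the choice of $y$ fixes a subspace $\alpha_y$ of the quotient, and the choice of $\zeta$ moves $S_y \cap \Gamma$ inside the preimage of $\alpha_y$.

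\subsection{Lifting a partial spread}

Let $A_1, \dots, A_b$ be quadratically independent subspaces of $U = \GF(q)^d \subseteq K^d$. {\bf From now on $n = \dim A_1 + \dots + \dim A_b$.} Choose a basis of each $A_h$ and list the vectors of all these bases as $u_1, \dots, u_n$. Let $h(j)$ be the index such that $u_j \in A_{h(j)}$. Note that $n$ may be much larger than $d$. We first realize the partial spread in the quotient.

\begin{prop}\label{base}
There exist a $d \times d$ matrix $M$ over $K$ and symmetric $d \times d$ matrices $G_1, \dots, G_b$ over $K$ such that
\begin{itemize}
\item[1)] $u_j^T M u_j = t_j^2$, for $1 \le j \le n$;
\item[2)] a vector $u \in U$ satisfies $G_h u = M u$ if and only if $u \in A_h$.
\end{itemize}
\end{prop}
\begin{proof}
Let $\lambda_h : A_h \rightarrow K$ be the $\GF(q)$--linear map with $\lambda_h(u_j) = t_j$ whenever $h(j) = h$. Then $\lambda_h(\sum c_j u_j)^2 = \sum c_j^2 t_j^2$. Hence the coordinates of $\lambda_h^2$ with respect to a fixed $\GF(q)$--basis of $K$ are quadratic forms on $A_h$. By applying quadratic independence to each coordinate, we get a matrix $M$ over $K$ such that
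$$
u^T M u = \lambda_h(u)^2, \quad \mbox{for all } u \in A_h, \; 1 \le h \le b.
$$
This proves {\em 1)}. Since $\lambda_h^2$ is additive, we also have $u^T M u' = u'^T M u$ for all $u, u' \in A_h$.

Fix $h$. Let $P$ be an invertible matrix over $\GF(q)$ whose first $\dim A_h$ columns form a basis of $A_h$, and write accordingly
$$
P^T M P = \begin{pmatrix} M_{11} & M_{12} \\ M_{21} & M_{22} \end{pmatrix}.
$$
We have just seen that $M_{11}$ is symmetric. There is a diagonal matrix $D$ such that $M_{22} + D$ is invertible. Indeed, each leading principal minor of $M_{22} + D$ is an affine function of the last entry of $D$ occurring in it, with the preceding minor as coefficient. So the entries of $D$ can be chosen successively to make all these minors non--zero. Define the symmetric matrix $G_h$ by
$$
P^T G_h P = \begin{pmatrix} M_{11} & M_{21}^T \\ M_{21} & D \end{pmatrix}.
$$
Then
$$
P^T (G_h + M) P = \begin{pmatrix} 0 & M_{12} + M_{21}^T \\ 0 & M_{22} + D \end{pmatrix}.
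$$
It follows that $(G_h + M) u = 0$ if and only if the last $d - \dim A_h$ coordinates of $P^{-1} u$ vanish. For $u \in U$ this means that $u \in A_h$.
\end{proof}

\begin{cons}\label{c1}
By Lemma \ref{sym}, choose $y_1, \dots, y_b \in F$ with $G(y_h) = G_h$. Since $\pi$ is surjective, there is a $K$--linear map $\psi : K^d \rightarrow F$ such that $\pi(\psi(a)) = Ma$ for all $a$. Define the $\GF(q)$--linear injection
$$
\iota : U \longrightarrow F \times F, \quad \iota(u) = (\varphi(u), \psi(u)).
$$
\end{cons}

Modulo $\gamma$, the subspace $\iota(A_h)$ now lies in $\alpha_{y_h}$. It remains to choose the lifts.

\begin{cons}\label{c2}
For $1 \le j \le n$ put
$$
w_j = \psi(u_j) + \varphi(u_j)\, y_{h(j)}^2 .
$$
By Lemma \ref{sym} and Proposition \ref{base}, $\pi(w_j) = M u_j + G_{h(j)} u_j = 0$, i.e., $w_j \in W$. Define $\zeta \in W^n$ by
$$
\zeta_1 = \frac{w_1}{t_1}, \qquad \zeta_j = \frac{w_j}{t_j} + \frac{w_{j-1}}{t_{j-1}}, \;\; 2 \le j \le n .
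$$
Then $t_j(\zeta_1 + \dots + \zeta_j) = w_j$ for every $j$.
\end{cons}

\begin{theorem}\label{spread}
Let $q$ be even, $d \ge 2$, $b \ge 1$, and let $A_1, \dots, A_b$ be quadratically independent subspaces of $U = \GF(q)^d$ whose dimensions add up to $n$. Let $m > 8d^2$ be odd and $F = \GF(q^{3^{n-1}m})$. Then there exist a linear injection $\iota : U \rightarrow F \times F$ and distinct members $S_{y_1}, \dots, S_{y_b}$ of a symplectic semifield spread of $F \times F$ such that
$$
S_{y_h} \cap \iota(U) = \iota(A_h), \quad 1 \le h \le b.
$$
\end{theorem}
\begin{proof}
Take $\iota$ and $y_1, \dots, y_b$ as in Construction \ref{c1} and $\zeta$ as in Construction \ref{c2}. By Lemma \ref{semifield}, $\cS_\zeta$ is a symplectic semifield spread. We check the two inclusions.

\medskip
\fbox{$\iota(A_h) \subseteq S_{y_h}$.}
\medskip

\noindent
Let $h(j) = h$. From Lemma \ref{sym} and Proposition \ref{base},
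$$
\big(\Tr_1(\varphi(u_j) y_h)\big)^2 = u_j^T G_h u_j = u_j^T M u_j = t_j^2 .
$$
Hence $\Tr_1(\varphi(u_j) y_h) = t_j$. By Lemma \ref{triangular}, $\Tr_i(\varphi(u_j) y_h)$ equals $t_j$ if $1 \le i \le j$ and $0$ if $i > j$. Therefore \eqref{short} becomes
$$
\varphi(u_j) * y_h = \varphi(u_j) y_h^2 + t_j (\zeta_1 + \dots + \zeta_j) = \varphi(u_j) y_h^2 + w_j = \psi(u_j).
$$
Thus $\iota(u_j) \in S_{y_h}$. These vectors span $\iota(A_h)$, and $S_{y_h}$ is a $\GF(q)$--subspace.

\medskip
\fbox{$S_{y_h} \cap \iota(U) \subseteq \iota(A_h)$.}
\medskip

\noindent
Let $u \in U$ with $\psi(u) = \varphi(u) * y_h$. Applying $\pi$ and Lemma \ref{sym} we get $Mu = G_h u$. By Proposition \ref{base}, $u \in A_h$.

\medskip

Since the subspaces $A_h$ are distinct, so are the subspaces $S_{y_h}$.
\end{proof}

\subsection{Solving the embedding problem}

In \cite{MW} the lines of a finite partial linear space are realized as cosets of members of a partial spread, and this yields a net. Theorem \ref{spread} allows us to go from a partial spread to a spread, provided that the former is quadratically independent. We show that this condition follows from the axiom that two points lie on at most one line.

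Let $\cL$ be a partial linear space with points $1, \dots, v$ and let $e_1, \dots, e_v$ be the standard basis of $U = \GF(q)^v$. For a line $\ell$ of $\cL$ put
$$
A_\ell = \langle e_i + e_j \;\; | \;\; i, j \in \ell \rangle .
$$
This subspace has dimension $|\ell| - 1$ and all its vectors are supported on $\ell$.

\begin{lemma}\label{indep}
The subspaces $A_\ell$ are quadratically independent.
\end{lemma}
\begin{proof}
Let a quadratic form $Q_\ell$ be given on each $A_\ell$. For $i < j$, put $c_{ij} = Q_\ell(e_i + e_j)$ if there is a line $\ell$ through $i$ and $j$, and $c_{ij} = 0$ otherwise. This is well defined, since such a line is unique. Let $Q(a) = \sum_{i < j} c_{ij} a_i a_j$. Then $Q(e_i + e_j) = Q_\ell(e_i + e_j)$ for all distinct $i, j \in \ell$.

Fix $k \in \ell$. The vectors $e_i + e_k$, $i \in \ell \setminus \{k\}$, form a basis of $A_\ell$, and the sum of two of them has the form $e_i + e_j$. A quadratic form is determined by its values on the vectors of a basis and on their pairwise sums. Hence $Q$ induces $Q_\ell$ on $A_\ell$.
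\end{proof}

\begin{theorem}\label{main}
Every finite partial linear space $\cL$ embeds in a finite projective plane. More precisely, suppose that $\cL$ has $v$ points, $b \ge 1$ lines and $f$ flags. Then, for every even prime power $q$ and every odd $m > 8v^2$, it embeds in an affine plane of order $q^{3^{f-b-1}m}$ defined by a symplectic semifield spread.
\end{theorem}
\begin{proof}
A space without lines embeds in any plane with enough points, so let $b \ge 1$. The dimensions of the subspaces $A_\ell$ add up to $f - b$. By Lemma \ref{indep} we may apply Theorem \ref{spread} with $d = v$ and $n = f-b$. We obtain an injection $\iota$ and a spread with distinct members $S_{y_\ell}$ such that $S_{y_\ell} \cap \iota(U) = \iota(A_\ell)$.

In the affine plane of this spread, send the point $i$ to $\iota(e_i)$ and the line $\ell$ to the coset $\iota(e_k) + S_{y_\ell}$, where $k$ is a fixed point of $\ell$. Both maps are injective. The image of $i$ lies on the image of $\ell$ if and only if $\iota(e_i + e_k) \in S_{y_\ell}$, that is, if and only if $e_i + e_k \in A_\ell$. This holds exactly when $i \in \ell$. Hence $\cL$ is embedded in the affine plane and in its projective completion.
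\end{proof}

\begin{remark}\label{partial}
The theorem also holds for finite {\em partial planes} in the sense of \cite{Hall}, where a line may be incident with fewer than two points. It suffices to add two new points to each line before embedding.
\end{remark}

\section{Substructures of finite planes}\label{s3}

In this section we collect some consequences of Theorem \ref{main} and we discuss the size of the plane.

\subsection{Subplanes and Latin squares}

A subplane of $\PG(2,p^e)$, $p$ prime, has order a power of $p$. Non--Desarguesian planes of order $p^e$ may contain subplanes of order $2$ with $p \ne 2$ \cite{N}, or of order $3$ with $p \ne 3$ \cite{CM}. We are not aware of earlier examples in which the subplane has order greater than $3$ and prime to $p$.

\begin{cor}
Let $\Pi_1, \dots, \Pi_r$ be finite projective planes. There is a semifield plane of even order which contains a subplane isomorphic to $\Pi_i$ for every $i$.
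\end{cor}
\begin{proof}
Apply Theorem \ref{main} to the disjoint union of $\Pi_1, \dots, \Pi_r$.
\end{proof}

A set of mutually orthogonal Latin squares of order $N$ is {\em complete} if it has $N-1$ members.

\begin{cor}
Let $L_1, \dots, L_r$ be mutually orthogonal Latin squares. There is a complete set of mutually orthogonal Latin squares, of order a power of $2$, in which $r$ distinct members contain $L_1, \dots, L_r$, respectively, as subsquares on the same rows and columns.
\end{cor}
\begin{proof}
The squares define a net whose points are the cells and whose $r+2$ parallel classes are given by the rows, the columns and the symbols of each square. For each class add a new point to all its lines, and add a line $\ell_\infty$ consisting of the new points. Embed the resulting partial linear space in a projective plane of order $N$ by Theorem \ref{main}, and delete the image of $\ell_\infty$ with its points. We get an affine plane in which the classes of the net lie in $r+2$ distinct parallel classes. Use the first two of these as rows and columns. The other $N-1$ parallel classes of the plane, with suitably named symbols, give the required squares.
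\end{proof}

\begin{cor}
A universal first order sentence about points, lines and incidence which holds in all finite projective planes holds in all projective planes.
\end{cor}
\begin{proof}
If the sentence fails in some plane, then it fails on finitely many points and lines, and these form a finite partial plane. By Remark \ref{partial} it fails in a finite projective plane.
\end{proof}

\begin{remark}
Conant and Kruckman \cite{CK} proved that the theory of existentially closed projective planes has a prime model if and only if every finite partial plane embeds in a finite projective plane. Hence this prime model exists.
\end{remark}

\subsection{The order of the plane}

Since $f - b \le \binom{v}{2}$, the order given by Theorem \ref{main}, for $q = 2$ and $m = 8v^2+1$, is at most doubly exponential in $v^2$. For semifield planes, no polynomial bound is possible.

\begin{prop}\label{lower}
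For every sufficiently large $v$, there is a partial linear space with $v$ points which embeds in no semifield plane of order at most $2^{v^{2/3}/3}$.
\end{prop}
\begin{proof}
Let $s = \lfloor v/3 \rfloor$. A Latin square of order $s$ gives $s^2$ triples of $\{1, \dots, v\}$, pairwise sharing at most one point. Take any subset of these triples as lines, and let every pair of points not yet joined be a line. We obtain $2^{s^2}$ distinct partial linear spaces on $\{1, \dots, v\}$. Under an embedding of one of them, three points are collinear if and only if their images are. So the space is determined by the plane and by the images of $1, \dots, v$.

Put $L = v^{2/3}/3$. The additive group of a presemifield of order $N \le 2^L$ is elementary abelian. If $N = p^e$, it carries at most $p^{e^3} \le 2^{L^3}$ biadditive products, and the corresponding projective planes have at most $N^3$ points. Hence at most $2^{L + L^3 + 3vL}$ of our spaces embed in a semifield plane of order at most $2^L$. The exponent is $v^2/27 + O(v^{5/3})$, which is smaller than $s^2$ for large $v$.
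\end{proof}

\begin{remark}
The gap between Theorem \ref{main} and Proposition \ref{lower} remains open. Also, Lemma \ref{semifield} depends on the characteristic being $2$, and we do not know whether every finite partial linear space embeds in a finite projective plane of odd order.
\end{remark}

\begin{thebibliography}{99}

\bibitem{CM} C. Caliskan, G.E. Moorhouse, Subplanes of order 3 in Hughes planes, {\em Electron. J. Combin.} 18 (2011), Paper 2.

\bibitem{CK} G. Conant, A. Kruckman, Independence in generic incidence structures, {\em J. Symb. Log.} 84 (2019), 750--780.

\bibitem{CMP} A. Cossidente, G. Marino, F. Pavese, Subspace code constructions, arXiv preprint, May 2019.

\bibitem{D} P. Dembowski, {\em Finite Geometries}, Springer, Berlin, 1968.

\bibitem{E} P. Erd\H{o}s, Some old and new problems in various branches of combinatorics, {\em Congr. Numer.} 23 (1979), 19--37.

\bibitem{ET} P. Erd\H{o}s, P. Tur\'an, On a problem of Sidon in additive number theory, and on some related problems, {\em J. London Math. Soc.} 16 (1941), 212--215.

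\bibitem{G} B. Ganter, Endliche Vervollst\"andigung endlicher partieller Steinerscher Systeme, {\em Arch. Math.} 22 (1971), 328--332.

\bibitem{GT} H. Gluesing-Luerssen, C. Troha, Construction of subspace codes through linkage, {\em Adv. Math. Commun.} 10 (2016), 525--540.

\bibitem{Hall} M. Hall, Projective planes, {\em Trans. Amer. Math. Soc.} 54 (1943), 229--277.

\bibitem{KW} W.M. Kantor, M.E. Williams, Symplectic semifield planes and $\mathbb{Z}_4$--linear codes, {\em Trans. Amer. Math. Soc.} 356 (2004), 895--938.

\bibitem{K} S. Kurz, Subspaces intersecting in at most a point, arXiv:1907.02728.

\bibitem{M} K. Metsch, {\em Linear Spaces with Few Lines}, Lecture Notes in Mathematics 1490, Springer, Berlin, 1991.

\bibitem{MW} G.E. Moorhouse, J. Williford, Embedding finite partial linear spaces in finite translation nets, {\em J. Geom.} 91 (2009), 73--83.

\bibitem{N} H. Neumann, On some finite non-desarguesian planes, {\em Arch. Math.} 6 (1955), 36--40.

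\bibitem{W} D.J.A. Welsh, {\em Matroid Theory}, Academic Press, London, 1976.

\end{thebibliography}

\end{document}
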